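\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{\bfseries Critical Slowdown of the Random Walk\\ on Mean-Field Dynamical Percolation}
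\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random walk on dynamical percolation with updating rate $\beta$, and determine how it slows down near the percolation threshold as $\beta\to0$. On $\Z^d$ with $d\ge11$, we prove that the critical diffusion constant is of order $\beta^{3/4}$. Earlier work placed it between $\beta$ and $\beta^{1/2}\log(1/\beta)$. We obtain the same order for the speed on every regular tree, and on the growth-and-segmentation Poisson-Galton-Watson tree, which Dort and Jacob identified as the local limit of the dynamical Erd\H os-R\'enyi graph. At density $p_c(1+\eps)$, the critical behaviour persists in the window $|\eps|\le\beta^{1/4}$. Below the window the order is $\beta/|\eps|$. Above it the order is at most $\eps^3$, and on trees it is exactly $\eps^3$. All estimates hold up to multiplicative constants.
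\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations}

Dort and Jacob \cite{DJ} carried the theory of local weak limits over to graphs that change with time. Their guiding example is \textbf{dynamical percolation} \cite{HPS} on the complete graph: every pair among $n$ vertices is refreshed at rate $\beta$, and is then declared open with probability $\kappa/n$. They proved that this process, seen from a uniform vertex, converges to an evolving random tree, the \textbf{growth-and-segmentation Poisson-Galton-Watson tree} $GSPGW(\kappa,\beta)$. Such a limit is meant to carry processes that evolve together with the graph, and they name random walks among the natural candidates.

The random walk on dynamical percolation was introduced by Peres, Stauffer and Steif \cite{PSS15}. It may only cross edges that are currently open. Its long-time behaviour is summarised by one number, the diffusion constant on $\Z^d$ or the speed on a tree. When updates are slow, this number feels the percolation transition. Below the threshold the walk sits in a small cluster and waits for an update, so it is slowed down by a factor of order $\beta$. Above the threshold it can travel along an infinite cluster without waiting. At the threshold there are clusters of all sizes, and the larger a cluster is, the sooner it breaks. This raises the following question.
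\begin{center}
\itshape At which rate does the walk slow down at criticality,\\ and how does it cross over to the two neighbouring phases?
\end{center}
We answer it for high-dimensional lattices, for regular trees, and for the limit of \cite{DJ}. Here are two special cases of our results.

\begin{prop}[Theorem \ref{thm:lattice} at criticality]
For the walk $X$ on critical dynamical percolation on $\Z^d$, $d\ge11$, we have uniformly in $\beta\in(0,1]$
\[
\lim_{t\to\infty}\frac{\E|X_t|^2}{t}\asymp\beta^{3/4}.
\]
\end{prop}

\begin{prop}[Informal version of Theorem \ref{thm:GS}]
The speed of the walk on $GSPGW(\kappa,\beta)$ is of order $\beta/(1-\kappa)$, $\beta^{3/4}$ or $(\kappa-1)^3$, according to whether $\kappa$ lies below, inside or above the window $|\kappa-1|\le\beta^{1/4}$.
\end{prop}

The exponent has a simple heuristic explanation. With probability about $1/R$, the walk is in a critical cluster of intrinsic diameter $R$. Such a cluster has about $R^2$ vertices and squared Euclidean diameter $R$. The walk needs time $R^3$ to cross it, and the dynamics needs time $1/(\beta R)$ to cut it into comparable pieces or to attach another one to it. Lasting displacement requires both events, so scale $R$ contributes
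\[
R^{-1}\cdot R\cdot\min(R^{-3},\beta R).
\]
This is largest for $R=\beta^{-1/4}$. The main difficulty is the lower bound on $\Z^d$, where one has to rule out that these displacements cancel in the long run.

\subsection{Relation with other Works}

\begin{itemize}
\item \emph{Away from criticality}, the order of the mean squared displacement in the subcritical phase was found in \cite{PSS15}. The supercritical torus is studied in \cite{PSS20}, the complete graph in \cite{OS20}, and a random-cluster environment in \cite{GGM}. Hermon and Sousi \cite{HS} compare the walk with simple random walk on general graphs, at the cost of a factor $1/\beta$.
\item \emph{At criticality}, the closest works are those of Gu, Jiang, Peres, Shi, Wu and Yang. They bound the diffusion constant on $\Z^d$, $d\ge11$, by $O(\beta^{1/2}\log(1/\beta))$ in \cite{Gu1}, and the speed on nonamenable unimodular transitive graphs by $O(\sqrt{\beta\log(1/\beta)})$ in \cite{Gu2}. To our knowledge the available lower bounds were of order $\beta$, and the exponent was not known on any graph. As in these works, we use reversibility to reduce the upper bound to one time window, during which the walk stays in a static percolation cluster.
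\item \emph{On static critical clusters}, the crossing time $R^3$ is due to Kesten \cite{Kes} for trees and to Kozma and Nachmias \cite{KN09} in high dimensions. The idea of giving length only to backbone edges, used in Section \ref{sec:upper}, comes from \cite{Kes} and from Ganguly and Lee \cite{GL}. The speed on static supercritical trees was computed in \cite{LPP}.
\item \emph{In physics}, scaling arguments for transport in rearranging percolation networks go back to the 1980s, see for instance \cite{GWSB}. We claim no novelty for the heuristic above. The order $\eps^3$ is the conductivity predicted by de Gennes \cite{dG}.
\end{itemize}

\subsection{Organisation of the Paper}

Section \ref{sec:model} defines the walks. Section \ref{sec:var} collects consequences of reversibility, and Section \ref{sec:static} the estimates on static percolation that we need. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}, except for the case of the $GSPGW$ tree. That case is treated in Section \ref{sec:GS}, together with an application to the dynamical Erd\H os-R\'enyi graph. The Appendix contains two classical estimates for branching processes, in the uniform form used here.

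\subsection*{Notations}

The letters $c,C$ denote positive constants that may change from line to line. On $\Z^d$ they depend only on $d$. On trees they are absolute, and in particular independent of the degree. We write $f\asymp g$ if $cg\le f\le Cg$. We write $\bP_p,\E_p$ when the density needs to be specified.

\section{Random Walks on Dynamical Percolation}\label{sec:model}

Until Section \ref{sec:GS}, the underlying graph is either the nearest-neighbour lattice $\Z^d$ with $d\ge11$, or the regular tree $\T_\Delta$ with $\Delta\ge3$. We write $\Delta$ for the degree in both cases. We view $\T_\Delta$ as the Cayley graph of the free product of $\Delta$ copies of $\Z/2\Z$, so that both graphs have an origin $o$ and a group of translations. Let $p_c$ be the bond percolation threshold, which equals $1/(\Delta-1)$ on $\T_\Delta$. We take
\[
p=p_c(1+\eps),\qquad |\eps|\le1/2,\qquad 0<\beta\le1 .
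\]
Thus $p\le3/4$ and $\Delta p\asymp1$.

In the \textbf{environment} $(\omega_t)_{t\ge0}$, each edge is refreshed independently at rate $\beta$, and is then open with probability $p$. The environment starts from its stationary law $\bP_p$. The \textbf{walk} $(X_t)_{t\ge0}$ starts at $o$ and crosses each open incident edge at rate $1$. The convention of \cite{PSS15}, with rate $1/\Delta$ per edge, differs by a linear time change.

To treat both graphs at once, we give each oriented edge an increment $s(x,y)=-s(y,x)$. On $\Z^d$ we put $s(x,y)=y_1-x_1$. On $\T_\Delta$ the increments are independent uniform signs, one per edge, fixed in time and independent of everything else. They are included in $\bP$ and $\bP_p$. Define the \textbf{height} $\Phi$ by $\Phi(o)=0$ and $\Phi(y)-\Phi(x)=s(x,y)$.

\begin{defi}
Let $M(t)=\E[\Phi(X_t)^2]$. The \textbf{transport coefficient} is $D(p,\beta)=\lim_{t\to\infty}M(t)/t$.
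\end{defi}

The limit exists by Lemma \ref{lem:var} below. On $\Z^d$ we have $M(t)=\E|X_t|^2/d$, so $D$ is the diffusion constant. On $\T_\Delta$ we have $M(t)=\E\dist(o,X_t)$, so $D$ is the speed.

We often use \textbf{mass transport}: if $f(x,y)$ is a translation-covariant random function, nonnegative or absolutely summable in expectation, then $\E\sum_yf(o,y)=\E\sum_yf(y,o)$. The environment is reversible, and given the environment the walk has symmetric jump rates. Mass transport therefore gives two standard facts, for every $T>0$.
\begin{itemize}
\item[(R1)] For $u\le T$, the law of $((\omega_t)_{t\le T},s)$ is unchanged when $X_u$ is translated to $o$.
\item[(R2)] The law of $((\omega_t)_{t\le T},s,(X_t)_{t\le T})$ is unchanged when time is reversed and $X_T$ is translated to $o$.
\end{itemize}
In particular the pair $(\omega_t,s)$ seen from $X_t$, which we denote by $\eta_t$, is a stationary reversible Markov process. We write $(P_t)$ for its semigroup.

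\section{Variational Tools}\label{sec:var}

For a function $F$ of $(\omega,s)$, let $F(\omega,x)$ be its value on the configuration seen from $x$. The \textbf{corrected height} associated with $F$ is
\[
\Psi(\omega,x)=\Phi(x)+F(\omega,x).
\]
We call $F$ \textbf{local} if it depends on finitely many edges. Let $\nabla_eF$ be the value of $F$ with $e$ open minus its value with $e$ closed. The \textbf{walking energy} and the \textbf{updating energy} of $F$ are
\[
\cW(F)=\sum_{x\sim o}\E_p\big[\omega(ox)\,(\Psi(\omega,x)-\Psi(\omega,o))^2\big],\qquad
\cU(F)=p(1-p)\sum_e\E_p\big[(\nabla_eF)^2\big].
\]
The next lemma is the classical variational formula for reversible environments \cite{DFGW}.

\begin{lem}\label{lem:var}
We have $D=\inf\{\cW(F)+2\beta\,\cU(F):F\text{ local}\}$. Moreover $M$ is nondecreasing, and $Dt\le M(t)\le\Delta pt$ for all $t\ge0$.
\end{lem}

\begin{proof}
Let $\varphi=\sum_{x\sim o}\omega(ox)s(o,x)$ be the local drift. Then $\Phi(X_t)-\int_0^t\varphi(\eta_u)\,du$ is a martingale with variance $\cW(0)t\le\Delta pt$. Under (R2), $\Phi(X_t)$ changes sign and the integral does not, so they are uncorrelated. Hence
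\[
M(t)=\cW(0)\,t-2\int_0^t(t-u)\langle\varphi,P_u\varphi\rangle\,du .
\]
Since $\langle\varphi,P_u\varphi\rangle\ge0$, the derivative $M'$ decreases from $\cW(0)$ to $D=\cW(0)-2\int_0^\infty\langle\varphi,P_u\varphi\rangle\,du$, which is nonnegative because $M\ge0$. This proves the last two claims.

Let $\mathcal D$ be the Dirichlet form of $\eta$. It is the sum of $\beta\,\cU$ and a bounded form, so local functions are a core. By the spectral theorem, the last integral equals $\sup_F\{2\langle\varphi,F\rangle-\mathcal D(F)\}$. Expanding the square and using mass transport gives $\cW(F)+2\beta\,\cU(F)=\cW(0)-4\langle\varphi,F\rangle+2\mathcal D(F)$, and the formula follows.
\end{proof}

\begin{lem}\label{lem:mono}
The coefficient $D(p,\beta)$ is nondecreasing in $p\in(0,1)$.
\end{lem}

\begin{proof}
Let $p<p'$ and define $q$ by $1-p'=(1-p)(1-q)$. Obtain $\omega'\sim\bP_{p'}$ from $\omega\sim\bP_p$ by opening each closed edge with probability $q$. Given a local $F'$, put $F=\E[F'(\omega')\mid\omega,s]$. Since $\omega\le\omega'$, Jensen's inequality gives $\cW(F)\le\cW(F')$, each energy being computed at its own density. Also $\nabla_eF=(1-q)\E[\nabla_eF'(\omega')\mid\omega,s]$ and $p(1-p)(1-q)^2\le p'(1-p')$, so $\cU(F)\le\cU(F')$.
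\end{proof}

For upper bounds we work on a time window $[0,T]$. The \textbf{accumulated configuration} $A=\max_{t\le T}\omega_t$ is a Bernoulli percolation of density $p'$, where
\begin{equation}\label{eq:acc}
p\le p'=1-(1-p)e^{-\beta pT}\le p(1+\beta T).
\end{equation}
Part (b) of the next lemma is the forward-backward martingale argument of Lyons and Zheng \cite{LZ}.

\begin{lem}\label{lem:window}
(a) Let $F\in L^2(\bP_p)$ and $\xi=\Psi(\omega_T,X_T)-\Psi(\omega_0,o)$. Then for all $t\ge0$,
\[
M(t)\le2(t/T+1)\,\E\xi^2+8\,\E_pF^2 .
\]
(b) Let $h$ be a bounded function of $(A,s)$, and let $H(x)=\Phi(x)+h(A,x)$. Then
\[
\E\big[(H(X_T)-H(o))^2\big]\le T\sum_{x\sim o}\E\big[A(ox)(H(x)-H(o))^2\big].
\]
\end{lem}

\begin{proof}
(a) Let $\xi_j$ be the increment of $\Psi(\omega_t,X_t)$ over $[(j-1)T,jT]$, and write $\E[\xi_1\mid\eta_0]=g(\eta_0)$. By (R2), $\E[\xi_1\mid\eta_T]=-g(\eta_T)$. For $i<j$ the Markov property gives $\E\xi_i\xi_j=-\langle g,P_{(j-i-1)T}g\rangle\le0$. Hence $\E(\xi_1+\dots+\xi_k)^2\le k\,\E\xi^2$. This sum equals $\Phi(X_{kT})+F(\eta_{kT})-F(\eta_0)$. Take $k=\lceil t/T\rceil$ and use that $M$ is nondecreasing.

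(b) Condition on the whole environment, and let $\mathcal L_u$ be the generator of the walk at time $u$. Put $Z=H(X_T)-H(o)$ and $Z'=\int_0^T\mathcal L_uH(X_u)\,du$. Then $Z-Z'$ is the final value of a martingale. By (R1) and $\omega_u\le A$, its second moment is at most the right-hand side of (b). Time reversal preserves $A$, so by (R2) the variables $Z$ and $Z'$ are uncorrelated. Thus $\E Z^2\le\E(Z-Z')^2$.
\end{proof}

\section{Near-Critical Clusters}\label{sec:static}

Let $\cC(x)$ be the open cluster of $x$, regarded as a graph, and let $|\cC(x)|$ be its number of vertices. Put
\[
\cC=\cC(o),\qquad\rad=\sup_{x\in\cC}|\Phi(x)|,\qquad\chi(p)=\E_p|\cC|,\qquad\tau(x)=\bP_p(o\lr x).
\]

\begin{prop}[Known estimates]\label{prop:inputs}
Let $p=p_c(1-\delta)$ with $0\le\delta\le1/2$. For all $n,r\ge1$,
\begin{align}
\bP_p(|\cC|\ge n)&\le Cn^{-1/2},\label{eq:vol}\\
\bP_p(\rad\ge r)&\le Cr^{-2}e^{-cr\sqrt\delta},\label{eq:arm}\\
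\chi(p)&\asymp1/\delta .\label{eq:chi}
\end{align}
On $\Z^d$, with $g(x)=(1+|x|)^{2-d}$, we also have
\begin{equation}\label{eq:twopoint}
\tau(x)\le Cg(x)e^{-c|x|\sqrt\delta}.
\end{equation}
\end{prop}

On $\Z^d$, \eqref{eq:vol} and \eqref{eq:chi} follow from the triangle condition \cite{BA,AN}, which holds for $d\ge11$ \cite{HaS,FH}. The bounds \eqref{eq:arm} and \eqref{eq:twopoint} are proved in \cite{HMS}; for \eqref{eq:arm} see also \cite{CHS} and, when $\delta=0$, \cite{KN11}. For trees see the Appendix.

We also use the van den Berg-Kesten-Reimer inequality for disjoint occurrence \cite{Rei}. On $\Z^d$ it gives the usual tree-graph bounds \cite{AN}
\begin{equation}\label{eq:treegraph}
\E_p\big[|\cC|;\,x\in\cC\big]\le\chi\,(\tau*\tau)(x),\qquad\E_p|\cC|^2\le\chi^3,\qquad\E_p\sum_{x\in\cC}\dist_\omega(o,x)\le\chi^2,
\end{equation}
where $\dist_\omega$ is the distance along open paths. For the last one, count the vertices on a geodesic from $o$ to $x$.

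We need to go slightly above $p_c$. The tool is a version of an inequality of O'Donnell and Servedio \cite{OS07}.

\begin{lem}\label{lem:deriv}
Explore $\cC$ edge by edge, stopping when it is exhausted or when $n$ vertices have been found. If $f$ is a function of the outcome, then
\[
p\,\Big|\frac{d}{dp}\E_pf\Big|\le C\big(\E_pf^2\cdot\E_p[|\cC|\wedge n]\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\Sigma$ be the sum of $\omega(e)-p$ over the examined edges. The derivative equals $\E_p[f\Sigma]/(p(1-p))$. At most $\Delta(|\cC|\wedge n)$ edges are examined and $\Sigma$ is a stopped martingale, so $\E_p\Sigma^2\le\Delta p\,\E_p[|\cC|\wedge n]$. Apply the Cauchy-Schwarz inequality.
\end{proof}

\begin{lem}\label{lem:near}
Let $\rho\ge2$ be an integer and $p\le p_c(1+\rho^{-2})$. For integers $1\le r\le\rho$,
\begin{equation}\label{eq:near}
\E_p[|\cC|\wedge r^4]\le Cr^2,\qquad\bP_p(\rad\ge r)\le Cr^{-2}.
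\end{equation}
Let $\mathcal A_k$ be the event that an open path with at most $k$ edges joins $o$ to $\{|\Phi|\ge\rho\}$. For $1\le k\le\rho^2$,
\begin{equation}\label{eq:fast}
\bP_p(\mathcal A_k)\le C\rho^{-2}e^{-c\rho/\sqrt k}.
\end{equation}
\end{lem}

\begin{proof}
By monotonicity we may take $p=p_c(1+\rho^{-2})$. Let $m(q)=\E_q[|\cC|\wedge r^4]$. Then $m(p_c)\le Cr^2$ by \eqref{eq:vol}, and $q\,m'(q)\le Cr^2m(q)$ by Lemma \ref{lem:deriv}. Integrating from $p_c$ to $p$ gives the first bound. In particular $\bP_p(|\cC|\ge r^4)\le Cr^{-2}$.

Next let $u(q)=\bP_q(\rad\ge r,\ |\cC|<r^4)$. Lemma \ref{lem:deriv} gives $q\,u'(q)\le Cr\sqrt{u(q)}$ for $q\le p$. By \eqref{eq:arm}, $\sqrt{u(p)}\le C/r+Cr\rho^{-2}\le C/r$, which gives the second bound.

Finally, thin the configuration to density $q=p_c(1-1/(2k))$. A given open path with at most $k$ edges survives with probability at least $(q/p)^k\ge1/(2e)$. So $\bP_p(\mathcal A_k)\le2e\,\bP_q(\rad\ge\rho)$, and \eqref{eq:arm} gives \eqref{eq:fast}.
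\end{proof}

\section{Main Results}\label{sec:main}

All our results are expressed through the function
\[
S(\eps,\beta)=
\begin{cases}
\beta/|\eps| & \text{if }\eps\le-\beta^{1/4},\\
\beta^{3/4} & \text{if }|\eps|\le\beta^{1/4},\\
\eps^3 & \text{if }\eps\ge\beta^{1/4}.
\end{cases}
\]

\begin{thm}[Diffusion constant in high dimensions]\label{thm:lattice}
Let $d\ge11$. There are $c,C>0$, depending only on $d$, such that for $0<\beta\le1$ and $p=p_c(1+\eps)$ with $|\eps|\le1/2$,
\[
D(p,\beta)\le C\,S(\eps,\beta),\qquad\text{and}\qquad D(p,\beta)\ge c\,S(\eps,\beta)\quad\text{if }\eps\le\beta^{1/4}.
\]
At $p=p_c$ we have moreover, for all $t\ge0$,
\begin{equation}\label{eq:finite}
c\,\beta^{3/4}t\le M(t)\le C\big(\beta^{3/4}t+\log(2/\beta)\big).
\end{equation}
\end{thm}

\begin{thm}[Speed on regular trees]\label{thm:tree}
On $\T_\Delta$ we have $D(p,\beta)\asymp S(\eps,\beta)$, uniformly in $\Delta\ge3$, $0<\beta\le1$ and $|\eps|\le1/2$. The bounds \eqref{eq:finite} hold at $p=p_c$.
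\end{thm}

The uniformity in $\Delta$ lets us reach the limit object of \cite{DJ}, whose definition is recalled in Section \ref{sec:GS}.

\begin{thm}[Speed on the growth-and-segmentation tree]\label{thm:GS}
Let $|X_t|$ be the distance from the root of the walk on $GSPGW(\kappa,\beta)$. For $1/2\le\kappa\le3/2$ and $0<\beta\le1$, the speed $v(\kappa,\beta)=\lim_{t\to\infty}\E|X_t|/t$ exists, and
\[
v(\kappa,\beta)\asymp S(\kappa-1,\beta).
\]
\end{thm}

One case is not covered: the lower bound on $\Z^d$ above the window, where Lemma \ref{lem:mono} only yields $c\beta^{3/4}$. As $\beta\to0$, the coefficient $D(p,\beta)$ decreases to $\inf_F\cW(F)$, which is twice the effective conductivity of static percolation. Theorem \ref{thm:lattice} bounds this conductivity by $C\eps^3$. The missing inequality is therefore equivalent to the other half of de Gennes' prediction, which we do not prove.

\begin{conj}
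On $\Z^d$ with $d\ge11$, we have $D(p,\beta)\ge c\,\eps^3$ for all $\beta>0$ and $0<\eps\le1/2$.
\end{conj}

\subsection*{Sketch of Proofs}

For the upper bound we replace $\Phi$ by a function that stays within $O(\rho)$ of it and varies only at vertices having two disjoint arms of height $\rho$. This function has energy $O(\rho^{-6})$, and it is constant on small clusters. We correct the height by the maximum of $\Phi$ over the current cluster, which removes the logarithm that the small clusters would otherwise contribute.

For the lower bound we work slightly below $p_c$ and prove that no corrected height can have both energies small.

\begin{prop}[Competition between the two energies]\label{prop:key}
For every integer $R\ge1$ there is a density $p\in[p_c/2,\,p_c(1-1/(2R))]$ at which every local $F$ satisfies
\[
\cU(F)+R^4\,\cW(F)\ge cR .
\]
\end{prop}

On trees this follows from an explicit test function. On $\Z^d$ we look at two distinct adjacent clusters of size about $R^2$. If both energies are small, $\Psi$ has nearly the same average on the two clusters, since opening one edge joins them. A decorrelation estimate shows that each average may be replaced by a function of its own cluster alone. But these two functions are essentially independent, and each is spread over a range $\sqrt R$.

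\section{Proofs of Main Results}\label{sec:proofs}

\subsection{Upper Bounds}\label{sec:upper}

\begin{prop}\label{prop:upper}
For all $t\ge0$ we have $M(t)\le C\,S(\eps,\beta)\,t+C'$, where $C'$ depends only on $\eps$ and $\beta$, and on $d$ in the lattice case. When $\eps=0$ one can take $C'=C\log(2/\beta)$.
\end{prop}

Let $L(\omega,x)=\sup_{y\in\cC(x)}\Phi(y)-\Phi(x)$, and write $L=L(\omega,o)$. It is increasing in $\omega$, and $0\le L\le\rad$. We use twice the following remark: if $F\ge0$ is increasing in $\omega$, then
\begin{equation}\label{eq:incr}
\E\big[(F(A)-F(\omega_0))^2\big]\le\E_{p'}F^2-\E_pF^2 .
\end{equation}

\subsubsection{Below the Window}

Suppose $\delta=-\eps\ge\beta^{1/4}$. Take $F=L$ and $T=\delta/(2\beta)$, so that $p'\le p_c(1-\delta/2)$ by \eqref{eq:acc}. The walk stays in one cluster of $A$ during $[0,T]$, and $\Phi+L(A,\cdot)$ is constant on that cluster. Hence
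\[
\xi=\big[L(A,o)-L(\omega_0,o)\big]-\big[L(A,X_T)-L(\omega_T,X_T)\big].
\]
The two brackets have the same law by (R2), so $\E\xi^2\le4(\E_{p'}L^2-\E_pL^2)$ by \eqref{eq:incr}. For $q\in[p,p']$, \eqref{eq:arm} and \eqref{eq:chi} give $\E_qL^4\le C/\delta$ and $\chi(q)\le C/\delta$. Apply Lemma \ref{lem:deriv} to $f=L^2\1_{\{|\cC|<n\}}$, integrate over $[p,p']$, and let $n\to\infty$. We get
\[
\E\xi^2\le C\delta^{-1}\log(p'/p)\le C .
\]
Since $1/T=2\beta/\delta$ and $\E_pL^2\le C/\delta$, Lemma \ref{lem:window}(a) proves the proposition in this case.

\subsubsection{A Function of Small Energy}

\begin{lem}\label{lem:taut}
Let $\rho\ge2$ be an integer, and let $A$ be a percolation of density $p'\le p_c(1+\rho^{-2})$. There is a function $h$ of $(A,s)$ such that:
\begin{itemize}
\item[(i)] $0\le h\le4\rho$, and $h=L(A,o)$ when $\rad<\rho/2$;
\item[(ii)] $H=\Phi+h(A,\cdot)$ satisfies $\sum_{x\sim o}\E[A(ox)(H(x)-H(o))^2]\le C\rho^{-6}$.
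\end{itemize}
\end{lem}

\begin{proof}
An \emph{arm} from $z$ is a self-avoiding open path from $z$ to a vertex $y$ with $|\Phi(y)-\Phi(z)|\ge\rho$. Let $k(z)$ be the least $k$ such that $z$ has two edge-disjoint arms, one of them with at most $k$ edges. Put $\ell(z)=\rho/(k(z)\wedge\rho^2)$ if two such arms exist, and otherwise put $k(z)=\infty$ and $\ell(z)=0$. Give the open edge $zz'$ the length $\ell(z)+\ell(z')$, and let $\dist_\ell$ be the resulting pseudometric on each cluster. We claim that
\begin{equation}\label{eq:slab}
\dist_\ell(x,y)\ge\Phi(y)-\Phi(x)-4\rho .
\end{equation}

Take a self-avoiding open path from $x$ to $y$, and an integer interval $[a,a+2\rho]$ contained in $[\Phi(x)+\rho,\Phi(y)-\rho]$. Since $\Phi$ has increments in $\{-1,0,1\}$, the path has a piece going from height $a$ to height $a+2\rho$, whose inner vertices have heights strictly in between. Say this piece has $n$ edges. Each of its vertices $z$ has an arm with at most $n$ edges, leading to one end of the piece. Following the path in the opposite direction, up to $x$ or $y$, gives a second, disjoint arm. Thus $\ell(z)\ge\rho/n$, and the piece has length at least $2\rho$. Intervals with disjoint interiors give edge-disjoint pieces, and there is room for $\lfloor(\Phi(y)-\Phi(x)-2\rho)/(2\rho)\rfloor$ of them. This proves \eqref{eq:slab}.

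Now define
\[
H(x)=\sup_{y\in\cC(x)}\big\{\Phi(y)-\dist_\ell(x,y)\big\},\qquad h=H(o).
\]
By \eqref{eq:slab}, $0\le H-\Phi\le4\rho$. If $\rad<\rho/2$, then $\ell$ vanishes on $\cC$ and $h=L$. This is (i).

Since $H$ is $1$-Lipschitz for $\dist_\ell$, mass transport bounds the sum in (ii) by $4\,\E[\deg_A(o)\,\ell(o)^2]$. Two disjoint arms from $o$ use exactly two edges at $o$, and any other open edge at $o$ occurs disjointly from them. Therefore
\[
\E[\deg_A(o);\,k(o)\le k]\le(2+\Delta p')\,\bP_{p'}(\mathcal A_k)\,\bP_{p'}(\rad\ge\rho).
\]
The same holds for the event $\{k(o)<\infty\}$, with $\{\rad\ge\rho\}$ in place of $\mathcal A_k$. Finally,
\[
\ell(o)^2\le\rho^{-2}\1_{\{k(o)<\infty\}}+\rho^{-2}\sum_{j\ge0}4^{j+1}\1_{\{k(o)\le2^{-j}\rho^2\}} .
\]
By Lemma \ref{lem:near}, $\E[\deg_A(o)\ell(o)^2]\le C\rho^{-6}\big(1+\sum_j4^je^{-c2^{j/2}}\big)\le C\rho^{-6}$.
\end{proof}

\subsubsection{Inside and Above the Window}

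Suppose $\eps>-\beta^{1/4}$. Put $\delta=\eps\vee\beta^{1/4}$, so that $S(\eps,\beta)=\delta^3$, and let $\rho=\lfloor(3\delta)^{-1/2}\rfloor$. If $\rho<2$, then $\delta>1/12$ and the bound $M(t)\le\Delta pt$ suffices.

Otherwise take $T=1/(3\beta\rho^2)$ and $F=L\wedge\rho$. By \eqref{eq:acc}, $p'\le p_c(1+\rho^{-2})$. With $h$ and $H$ from Lemma \ref{lem:taut},
\[
\xi=\big[H(X_T)-H(o)\big]+\big[h(A,o)-F(\omega_0,o)\big]-\big[h(A,X_T)-F(\omega_T,X_T)\big].
\]
The first bracket has second moment at most $CT\rho^{-6}$, by Lemma \ref{lem:window}(b). The other two have the same law by (R2). By Lemma \ref{lem:taut}(i) and \eqref{eq:incr}, their second moment is at most
\[
16\rho^2\,\bP_{p'}(\rad\ge\rho/2)+\E_{p'}F^2-\E_pF^2 .
\]
The first term is bounded, by \eqref{eq:near}. For the rest, let $f=F^2\1_{\{|\cC|<\rho^4\}}$. For $q\in[p,p']$, \eqref{eq:near} gives $\E_qf^2\le C\rho^2$ and $\E_q[|\cC|\wedge\rho^4]\le C\rho^2$. By Lemma \ref{lem:deriv},
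\[
\E_{p'}F^2-\E_pF^2\le\rho^2\,\bP_{p'}(|\cC|\ge\rho^4)+\E_{p'}f-\E_pf\le C+C\rho^2\log(p'/p)\le C .
\]
Altogether $\E\xi^2\le C(T\rho^{-6}+1)$, so
\[
\E\xi^2/T\le C(\rho^{-6}+\beta\rho^2)\le C\delta^3 .
\]
Also $\E_pF^2\le C\log\rho$ by \eqref{eq:near}. When $\eps=0$ we have $T\asymp\rho^6$, so that $\E\xi^2\le C$. Lemma \ref{lem:window}(a) completes the proof of Proposition \ref{prop:upper}. \qed

\subsection{Lower Bounds on Trees}

Write $b=\Delta-1$, and let $m=pb$ be the mean offspring. Fix a local $F$. We omit it from the energies, and we omit $\omega$ from $\Psi$.

\subsubsection{Proof of Proposition \ref{prop:key} on Trees}

Take $m=1-1/(2R)$. The sphere $V_R=\{y:\dist(o,y)=R\}$ then satisfies $1/2\le|V_R|\,p^R\le3/2$.

We first construct a harmonic version of $\Phi$. Orient each edge arbitrarily, and let $\dist(x,e)$ be the distance from $x$ to the nearer end of $e$. Put $h_e(x)=\Delta^{-1}b^{-\dist(x,e)}$ if $x$ is on the tail side of $e$, and $h_e(x)=1-\Delta^{-1}b^{-\dist(x,e)}$ otherwise. This function is harmonic on $\T_\Delta$. The series
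\[
\Theta(x,y)=\sum_es(e)\,\big(h_e(y)-h_e(x)\big)
\]
converges in $L^2$, is antisymmetric, and does not depend on the orientations. It has three properties.
\begin{itemize}
\item By the mean value property, $\sum_{y\in V_R}\Theta(o,y)=0$.
\item For $y\in V_R$, each edge of the path $[o,y]$ contributes at least $1-2/\Delta$ to $\E[\Theta(o,y)\Phi(y)]$. This expectation is therefore at least $R/3$.
\item If $[o,y]$ and $[o,y']$ share $k$ edges, then $|\E[\Theta(o,y)\Theta(o,y')]|\le k+C$.
\end{itemize}
For the third one, write $\Theta(o,y)=\Phi(y)+u(y)-u(o)$, where $u(z)=\sum_e\pm s(e)\Delta^{-1}b^{-\dist(z,e)}$ with deterministic signs. We have $\E[\Phi(y)\Phi(y')]=k$ and $\E u(z)^2\le1$. Also $|\E[u(z)\Phi(y)]|\le C$, because a path has at most two edges at each given distance from $z$.

Let $G=\sum_{y\in V_R}\1_{\{o\lr y\}}\Theta(o,y)$. By mass transport and antisymmetry,
\begin{equation}\label{eq:treeid}
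I:=\E\sum_{y\in V_R}\1_{\{o\lr y\}}\Theta(o,y)\big(\Psi(y)-\Psi(o)\big)=p^R\sum_{y\in V_R}\E[\Theta(o,y)\Phi(y)]-2\,\E[FG].
\end{equation}
The first term on the right is at least $R/6$. We bound $I$ by the walking energy and $\E[FG]$ by the updating energy.

Expand $\Psi(y)-\Psi(o)$ along $[o,y]$ and use mass transport. This gives
\[
I=\sum_{x\sim o}\E\big[\omega(ox)\,\theta(o,x)\,(\Psi(x)-\Psi(o))\big],
\]
where $\theta(o,x)$ is the sum of $\Theta(z,z')$ over the open paths $[z,z']$ of length $R$ that cross the edge from $o$ to $x$. Given that this edge is open, the number of such paths is $N=\sum_{k<R}Z_kZ'_{R-1-k}$, where $Z,Z'$ are independent Galton-Watson processes with $\mathrm{Bin}(b,p)$ offspring. Since $\E Z_k^2\le k+1$, we have $\E N^2\le R^4$. Averaging first over the signs, $\E[\omega(ox)\theta(o,x)^2]\le p(R+C)R^4$. Hence $I^2\le CR^5\,\cW$.

For fixed $s$, expand $F$ and $G$ in the orthonormal basis $w_B=\prod_{e\in B}(\omega(e)-p)/\sqrt{p(1-p)}$, indexed by finite sets of edges. We have $\cU=\E\sum_B|B|\widehat F(B)^2$, and $\widehat G(\emptyset)=0$ by the mean value property. Thus
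\[
\E[FG]^2\le\cU\cdot\E\sum_{B\ne\emptyset}\widehat G(B)^2/|B| .
\]
Now $\1_{\{o\lr y\}}=p^R\sum_{B\subset[o,y]}((1-p)/p)^{|B|/2}w_B$. A pair $y,y'$ whose paths share $k\ge1$ edges therefore contributes to the last expectation at most
\[
(k+C)\,p^{2R-k}\sum_{j=1}^k\frac1j\binom kj(1-p)^jp^{k-j}\le(k+C)\,p^{2R-k}\,\frac{2}{(k+1)(1-p)}\le Cp^{2R-k}.
\]
There are at most $|V_R|b^{R-k}\le Cp^{k-2R}$ such pairs, and pairs with $k=0$ contribute nothing. Summing over $k\le R$ gives $\E[FG]^2\le CR\,\cU$.

By \eqref{eq:treeid}, $R\le C\sqrt{R^5\cW}+C\sqrt{R\,\cU}$, which is the claim. \qed

\subsubsection{The Supercritical Phase}

The following static estimate is in essence known \cite{LPP}. We include a proof that is uniform in $\Delta$.

\begin{lem}\label{lem:super}
On $\T_\Delta$, if $0<\eps\le1/2$, then $\cW(F)\ge c\,\eps^3$ for every local $F$.
\end{lem}

\begin{proof}
Here $m=1+\eps$. For an oriented edge $(x,y)$, let $W_{xy}$ be the martingale limit of the open Galton-Watson tree growing from $y$ away from $x$. Then
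\[
W_{xy}=m^{-1}\sum_{z\sim y,\,z\ne x}\omega(yz)W_{yz},\qquad\E W=1,\qquad\E W^2\le1+1/\eps .
\]
Given oriented edges $e$ and $f$, let $\gamma$ be the shortest path containing both, and say it has $n+1$ edges. Let $W,W'$ be the martingale limits growing outwards from its two ends. Put $i_e(f)=\pm m^{-n}\1_{\{\gamma\text{ open}\}}WW'$, with the plus sign when $e$ and $f$ point the same way along $\gamma$. By the recursion, $i_e$ is a divergence-free flow on open edges. So is $\theta=\sum_es(e)i_e$, where each edge is taken with one orientation. The signs being independent,
\[
\E[\theta(f)s(f)]=p,\qquad\E\theta(f)^2=p(\E W^2)^2\Big(1+2\sum_{n\ge1}m^{-n}\Big)\le Cp\,\eps^{-3}.
\]
As $\theta$ has no divergence, mass transport gives $\sum_{x\sim o}\E[\theta(o,x)(\Psi(x)-\Psi(o))]=\Delta p$. The Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\subsection{Lower Bound on the Lattice}

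We now prove Proposition \ref{prop:key} on $\Z^d$. Fix a local $F$.

For bounded $R$, take $p=p_c/2$. With the drift $\varphi$ from Lemma \ref{lem:var}, mass transport gives
\[
\sum_{x\sim o}\E\big[\omega(ox)s(o,x)(\Psi(x)-\Psi(o))\big]=2p-2\,\E[\varphi F].
\]
The left side is at most $C\sqrt\cW$. Since $\E\varphi=0$ and $\Var F\le\cU$ by the Efron-Stein inequality, $|\E[\varphi F]|\le C\sqrt\cU$. Hence $\cU+\cW\ge c$. From now on $R$ is larger than a constant depending on $d$.

\subsubsection{Good Edges}

By \eqref{eq:chi} and the mean value theorem, there are a constant $K_0$ and a density $p$ between $p_c(1-K_0/R)$ and $p_c(1-1/R)$ with $\chi'(p)\ge cR^2$. We fix this $p$. Note that $\chi\asymp R$.

For an oriented edge $e=(u,v)$, write $\cC^-_e=\cC(u)$ and $\cC^+_e=\cC(v)$. Given a constant $K$, we call $e$ \textbf{good} if these two clusters are distinct and:
\begin{itemize}
\item[(G1)] both are \textbf{large}, meaning that their sizes lie in $[R^2/K,KR^2]$;
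\item[(G2)] the average of $\dist_\omega(u,\cdot)$ over $\cC^-_e$ and that of $\dist_\omega(v,\cdot)$ over $\cC^+_e$ are at most $KR$;
\item[(G3)] $\sum_{x\in\cC^-_e}\sum_{y\in\cC^+_e}g(x-y)\le K$.
\end{itemize}
This notion is unchanged when $e$ is reversed.

\begin{lem}\label{lem:good}
If $K$ is a large enough constant, then $\bP(e\text{ is good})\asymp R^{-2}$.
\end{lem}

\begin{proof}
Consider the measure $Q(\mathcal B)=\E[|\cC^-_e||\cC^+_e|;\ \cC^-_e\ne\cC^+_e,\ \mathcal B]$. By Russo's formula and the symmetries of $\Z^d$, its total mass is $(1-p)\chi'(p)/(2d)\ge cR^2$. Given $\cC^-_e\not\ni v$, the cluster $\cC^+_e$ is formed in the complement of $\cC^-_e$, so it is stochastically smaller than an independent cluster of $v$. Hence the total mass is at most $\chi^2$, and \eqref{eq:vol} and \eqref{eq:treegraph} give
\[
Q\big(|\cC^-_e|<R^2/K\big)\le\frac{CR\chi}{\sqrt K},\qquad
Q\big(|\cC^-_e|>KR^2\big)\le\frac{\chi^4}{KR^2},\qquad
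Q\big(\text{(G2) fails for }\cC^-_e\big)\le\frac{\chi^3}{KR}.
\]
The same bounds hold for $\cC^+_e$. By the same domination, \eqref{eq:treegraph} and \eqref{eq:twopoint}, the $Q$-integral of the sum in (G3) is at most
\[
\chi^2\sum_{x,y}(\tau*\tau)(x-u)\,g(x-y)\,(\tau*\tau)(y-v)\le C\chi^2g^{*5}(u-v).
\]
The fivefold convolution $g^{*5}$ is finite because $d>10$. So the failure of any of the conditions has $Q$-mass $O(R^2/\sqrt K)$. For $K$ large we get $Q(e\text{ is good})\asymp R^2$, and (G1) turns this into the claim.
\end{proof}

We fix such a $K$ and absorb it into the constants. For a random variable $Z_e$ attached to oriented edges, we write
\[
\E_*[Z]=\sum_{v\sim o}\E\big[Z_{(o,v)};\ (o,v)\text{ is good}\big].
\]
Let $a^\pm_e$ be the average of $\Psi(\omega,\cdot)$ over $\cC^\pm_e$.

\subsubsection{Joining two Large Clusters}

\begin{lem}\label{lem:join}
We have $\E_*[(a^--a^+)^2]\le C(R^{-2}\,\cU+R^2\,\cW)$.
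\end{lem}

\begin{proof}
Let $e=(u,v)$ be good, and let $\omega^e$ be $\omega$ with $e$ opened. Let $\tilde a^\pm_e$ be the averages of $\Psi(\omega^e,\cdot)$ over the same vertex sets $\cC^\pm_e$. By Jensen's inequality and (G1),
\[
(\tilde a^\pm_e-a^\pm_e)^2\le KR^{-2}\sum_{x\in\Z^d}(\nabla_eF(\omega,x))^2 .
\]
By translation invariance, the right side has expectation at most $CR^{-2}\cU$.

It remains to bound $\tilde a^-_e-\tilde a^+_e$. Choose independent uniform vertices of $\cC^-_e$ and $\cC^+_e$, and join them by a geodesic of $\omega^e$. By (G2), its mean length is at most $2KR+1$. The Cauchy-Schwarz inequality gives
\[
(\tilde a^-_e-\tilde a^+_e)^2\le(2KR+1)\sum_{xy}\big(\Psi(\omega^e,x)-\Psi(\omega^e,y)\big)^2,
\]
where the sum is over the open edges of the cluster of $u$ in $\omega^e$.

Call an open oriented edge a \emph{good bridge} if it becomes good when it is closed. Passing from $\omega$ to $\omega^e$ multiplies probabilities by $p/(1-p)$. So by mass transport,
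\[
\E_*[(\tilde a^--\tilde a^+)^2]\le CR\sum_{x\sim o}\E\big[N\,\omega(ox)(\Psi(x)-\Psi(o))^2\big],
\]
where $N$ is the number of good bridges of $\cC$.

We show that $N\le CR$ always. Each good bridge has at least $R^4/K^2$ pairs $(x,y)$ with $x$ on its tail side and $y$ on its head side. A given pair arises from at most $\dist_\omega(x,y)$ bridges. If $\cC$ has a good bridge at all, then (G1), (G2) and the triangle inequality give $\sum_{x,y\in\cC}\dist_\omega(x,y)\le CR^5$. Hence $N\le CR$, and the last display is at most $CR^2\cW$.
\end{proof}

\subsubsection{Forgetting the Rest of the Environment}

For a finite connected subgraph $\mathsf C$ of $\Z^d$, define the deterministic number
\[
\bar a(\mathsf C)=\E\Big[\frac1{|\mathsf C|}\sum_{x\in\mathsf C}\Psi(\omega,x)\ \Big|\ \mathsf C\text{ is a cluster of }\omega\Big].
\]
It satisfies $\bar a(\mathsf C+z)=\bar a(\mathsf C)+z_1$. Put $\bar a^\pm_e=\bar a(\cC^\pm_e)$. Estimating $a^\pm-\bar a^\pm$ edge by edge would be too costly. We use instead that the many good edges around one cluster are nearly uncorrelated.

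\begin{lem}\label{lem:forget}
We have $\E_*|\bar a^--\bar a^+|\le\E_*|a^--a^+|+CR^{-2}\sqrt\cU$.
\end{lem}

\begin{proof}
Let $J_e=\sgn(\bar a^-_e-\bar a^+_e)$ if $e$ is good, and $J_e=0$ otherwise. Reversing $e$ changes the sign of $J_e$, so
\[
\E_*[J(a^--a^+)]=\E_*|\bar a^--\bar a^+|+2\,\E_*[J(a^--\bar a^-)].
\]
Let $a$ be the average of $\Psi$ over $\cC$. Let $Y=\sum_{e\in\partial\cC}J_e$, where $\partial\cC$ is the set of oriented edges leaving $\cC$. By mass transport,
\[
\E_*[J(a^--\bar a^-)]=\E\big[|\cC|^{-1}(a-\bar a(\cC))\,Y\big].
\]
Now $\bar a(\cC)=\E[a\mid\cC]$, and $Y=0$ unless $\cC$ is large. Therefore
\begin{equation}\label{eq:twovar}
\big|\E_*[J(a^--\bar a^-)]\big|\le KR^{-2}\big(\E\Var(a\mid\cC)\big)^{1/2}\big(\E\Var(Y\mid\cC)\big)^{1/2}.
\end{equation}

Given $\cC$, the edges not touching it are independent with density $p$. The Efron-Stein inequality, Jensen's inequality and mass transport give
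\[
\E\Var(a\mid\cC)\le p(1-p)\,\E\Big[\frac1{|\cC|}\sum_{x\in\cC}\sum_f(\nabla_fF(\omega,x))^2\Big]=\cU .
\]

For the second variance, condition on $\cC$, fix $e\in\partial\cC$, and write $B=\cC^+_e$. Let $\bar B$ be the set of vertices in $B$ or adjacent to it. Resample the edges that touch $B$ but not $\cC$, and call the result $\tilde\omega$. Given $(\cC,B)$, the configuration $\tilde\omega$ has the law of $\omega$ given $\cC$.

Let $e'=(u',v')\in\partial\cC$. If the cluster of $v'$ in $\tilde\omega$ avoids $\bar B$, then it is also the cluster of $v'$ in $\omega$, and $J_{e'}$ has the same value in both configurations. Hence
\[
\big|\E[J_{e'}\mid\cC,B]-\E[J_{e'}\mid\cC]\big|\le2\sum_{y\in\bar B}\tau(y-v').
\]
If $e$ is good, then by \eqref{eq:twopoint} and (G3) the sum of the right side over $e'\in\partial\cC$ is at most $C$. Since $J_e$ is a function of $(\cC,B)$,
\[
\Var(Y\mid\cC)=\sum_{e\in\partial\cC}\E\Big[J_e\sum_{e'\in\partial\cC}\big(\E[J_{e'}\mid\cC,\cC^+_e]-\E[J_{e'}\mid\cC]\big)\,\Big|\,\cC\Big]\le C\sum_{e\in\partial\cC}\bP(e\text{ is good}\mid\cC).
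\]
By mass transport, the last sum has expectation $\E_*|\cC^-|$, which is at most $C$ by (G1) and Lemma \ref{lem:good}. So \eqref{eq:twovar} is at most $CR^{-2}\sqrt\cU$.
\end{proof}

\subsubsection{Anticoncentration}

\begin{lem}\label{lem:anti}
We have $\E_*|\bar a^--\bar a^+|\ge cR^{-3/2}$.
\end{lem}

\begin{proof}
Let $r=\lambda\sqrt R$, where the small constant $\lambda$ is chosen below and $R\ge\lambda^{-2}$. We first show that for every real $z$,
\begin{equation}\label{eq:anti}
\bP\big(\cC\text{ is large},\ |\bar a(\cC)-z|\le r\big)\le C\sqrt\lambda\,/R .
\end{equation}
Let $N_z$ be the number of $x\in\cC$ with $|\bar a(\cC)-x_1-z|\le r$. By mass transport, the probability in \eqref{eq:anti} equals $\E[N_z/|\cC|;\ \cC\text{ is large}]$. Any two vertices counted by $N_z$ have first coordinates within $2r$ of each other. A second use of mass transport gives
\[
\E\Big[\frac{N_z^2}{|\cC|^2};\ \cC\text{ is large}\Big]\le\frac K{R^2}\sum_{y:\,|y_1|\le2r}\tau(y)\le\frac{Cr\sqrt R}{R^2}=\frac{C\lambda}R .
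\]
Here we used that, by \eqref{eq:twopoint}, the sum of $\tau$ over any hyperplane $\{y_1=j\}$ is at most $C\sqrt R$. Since $\bP(\cC\text{ is large})\le K\chi/R^2\le C/R$, the Cauchy-Schwarz inequality yields \eqref{eq:anti}.

Now let $\mathsf C^-\ni u$ and $\mathsf C^+\ni v$ be disjoint finite connected subgraphs, with $k$ edges of $\Z^d$ between them. Then
\[
\bP\big(\cC(u)=\mathsf C^-,\ \cC(v)=\mathsf C^+\big)=(1-p)^{-k}\,\bP(\cC(u)=\mathsf C^-)\,\bP(\cC(v)=\mathsf C^+).
\]
Condition (G3) forces $k\le C$. Summing first over $\mathsf C^+$ with \eqref{eq:anti}, and then over large $\mathsf C^-$, we obtain
\[
\bP\big(e\text{ is good},\ |\bar a^-_e-\bar a^+_e|\le r\big)\le C\sqrt\lambda\,R^{-2}.
\]
By Lemma \ref{lem:good}, we can choose $\lambda$ so that this is at most half of $\bP(e\text{ is good})$. Then $\E_*|\bar a^--\bar a^+|\ge c\,rR^{-2}$.
\end{proof}

By Lemmas \ref{lem:good} and \ref{lem:join} and the Cauchy-Schwarz inequality, $\E_*|a^--a^+|\le CR^{-2}\sqrt{\cU+R^4\cW}$. Together with Lemmas \ref{lem:forget} and \ref{lem:anti}, this gives
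\[
cR^{-3/2}\le CR^{-2}\sqrt{\cU+R^4\,\cW},
\]
which proves Proposition \ref{prop:key} on $\Z^d$. \qed

\subsection{Proof of Theorems \ref{thm:lattice} and \ref{thm:tree}}

All the upper bounds follow from Proposition \ref{prop:upper}.

Suppose $\eps\le\beta^{1/4}$. Put $\delta=\max(-\eps,\beta^{1/4})$, so that $S(\eps,\beta)=\beta/\delta$, and let $R=1\vee\lfloor1/(2\delta)\rfloor$. Then $R\asymp1/\delta$, $\beta R^4\le1$ and $1/(2R)\ge-\eps$. The density $q$ given by Proposition \ref{prop:key} is therefore at most $p$. By Lemmas \ref{lem:mono} and \ref{lem:var},
\[
D(p,\beta)\ge D(q,\beta)\ge\beta\inf_F\{R^4\cW(F)+\cU(F)\}\ge c\beta R\ge c\,S(\eps,\beta).
\]
On trees, the case $\eps\ge\beta^{1/4}$ follows from Lemmas \ref{lem:var} and \ref{lem:super}. The lower bound in \eqref{eq:finite} follows from $M(t)\ge Dt$. \qed

\section{Application to the Dynamical Erd\H os-R\'enyi Graph}\label{sec:GS}

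We recall the construction of $GSPGW(\kappa,\beta)$ from \cite{DJ}. At time $0$ it is a Galton-Watson tree with Poisson$(\kappa)$ offspring. Each edge is \textbf{segmented} at rate $\beta$: it stays in the tree but is closed from then on. Each vertex receives, at rate $\kappa\beta$, a new child carrying an independent Poisson$(\kappa)$ Galton-Watson tree. The walk starts at the root and crosses each unsegmented incident edge at rate $1$. Its distance $|X_t|$ from the root is measured in the full tree.

\begin{proof}[Proof of Theorem \ref{thm:GS}]
Let $M_\Delta$ be the function $M$ for $\T_\Delta$ with $p=\kappa/(\Delta-1)$, so that $\eps=\kappa-1$. We claim that $M_\Delta(t)\to\E|X_t|$ as $\Delta\to\infty$, for each $t$.

Fix a depth $r$. Explore the vertices of $\T_\Delta$ up to depth $r$ that can be reached from $o$ before time $t$ by crossing open edges in chronological order. When a vertex is first reached, the edges to its children have not been examined, so they are in equilibrium. A binomial number of them, with mean $\kappa+o(1)$, are open. The others open at total rate $\kappa\beta+o(1)$. An open edge closes at rate $\beta(1-p)$, and then reopens before time $t$ with probability at most $\beta pt$. Therefore the explored region can be coupled with the first $r$ generations of $GSPGW(\kappa,\beta)$ on $[0,t]$, so that they agree with probability tending to $1$. On this event the two walks can be coupled until their $r$-th jump.

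On $\T_\Delta$, the number of jumps before time $t$ is the sum of a martingale and of the time integral of the open degree at $X_u$. By (R1), its second moment is at most $C(t+t^2)$, uniformly in $\Delta$. Letting $r\to\infty$ shows that the limiting walk does not explode and that the distances converge in law. They are uniformly integrable, so the claim follows.

Each $M_\Delta$ is subadditive, by (R1) and the triangle inequality. So is the limit, and hence $v(\kappa,\beta)$ exists. By Lemma \ref{lem:var}, Theorem \ref{thm:tree} and Proposition \ref{prop:upper},
\[
c\,S(\eps,\beta)\,t\le M_\Delta(t)\le C\,S(\eps,\beta)\,t+C',
\]
with constants independent of $\Delta$. Let $\Delta\to\infty$ and then $t\to\infty$.
\end{proof}

Now consider stationary dynamical percolation on the complete graph with $n$ vertices, with density $\kappa/n$ and updating rate $\beta$. Run the walk from a uniform vertex, at rate $1$ per open edge. Let $\Lambda^n_t$ be the length of its trajectory on $[0,t]$, after backtracking steps have been erased repeatedly until none is left.

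\begin{cor}
Uniformly in $1/2\le\kappa\le3/2$ and $0<\beta\le1$,
\[
\lim_{t\to\infty}\lim_{n\to\infty}\frac{\E\Lambda^n_t}{t}\asymp S(\kappa-1,\beta).
\]
\end{cor}

\begin{proof}
By \cite[Theorem 5.3]{DJ}, for fixed $r$ and $t$, the dynamical ball of radius $r$ around a uniform vertex can be coupled on $[0,t]$ with that of $GSPGW(\kappa,\beta)$, so that they agree with probability tending to $1$. On a tree, erasing backtracks leaves the geodesic. The walk on the finite graph preserves the uniform measure, so its number of jumps is bounded in $L^2$ as above. Hence $\E\Lambda^n_t\to\E|X_t|$, and Theorem \ref{thm:GS} applies.
\end{proof}

\appendix
\section{Estimates for Branching Processes}

We prove Proposition \ref{prop:inputs} on $\T_\Delta$ with absolute constants. Let $b=\Delta-1$ and $m=pb=1-\delta$. The formula $\chi=1+\Delta p/\delta$ gives \eqref{eq:chi}.

Beyond each open edge at $o$ grows a Galton-Watson tree with $\mathrm{Bin}(b,p)$ offspring, on which $\Phi$ is a branching random walk with independent steps $\pm1$. As $\Delta p\le3/2$, a union bound reduces estimates on the depth and on $\rad$ to one such tree. We use the inequality
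\[
1-(1-z/b)^b\le z-z^2/4\qquad(0\le z\le1,\ b\ge2).
\]

At $m=1$, the probability $q_k$ of reaching generation $k$ satisfies $q_{k+1}\le q_k-q_k^2/4$, so $q_k\le4/k$. Each generation of $\cC$ has mean size at most $3/2$. Hence $\bP(|\cC|\ge n)\le C/k+Ck/n$, and taking $k=\lceil\sqrt n\rceil$ gives \eqref{eq:vol}.

Still at $m=1$, let $u(r)$ be the probability that the branching random walk reaches height $r$, and write $\bar u(r)=(u(r-1)+u(r+1))/2$. Then $u$ is the minimal nonnegative solution of $u(0)=1$ and $u(r)=1-(1-\bar u(r)/b)^b$ for $r\ge1$. The function $w(r)=16/(r+4)^2$ has $w(0)=1$, and with $y=r+4$ it satisfies
\[
0\le\bar w(r)-w(r)=\frac{16(3y^2-1)}{y^2(y^2-1)^2}\le\frac{64}{y^4}\le\frac{\bar w(r)^2}4 .
\]
So $w$ is a supersolution, and $u\le w$.

For $m=1-\delta$, consider the individuals that are the first in their line of descent to reach height $k$. Their expected number is $\E[m^{\sigma_k}]$, where $\sigma_k$ is the hitting time of $k$ by simple random walk on $\Z$. This equals $\exp(-k\operatorname{arccosh}(1/m))\le e^{-ck\sqrt\delta}$. Each of them has a descendant at height $r$ with probability at most $w(r-k)$. Taking $k=\lfloor r/2\rfloor$ and using the symmetry of the signs gives \eqref{eq:arm}. \qed

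\begin{thebibliography}{99}\small
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.
\bibitem{CHS} S. Chatterjee, J. Hanson and P. Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Comm. Math. Phys.} 403, 2023.
\bibitem{dG} P.-G. de Gennes. On a relation between percolation theory and the elasticity of gels. \emph{J. Physique Lett.} 37, 1976.
\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein and W. D. Wick. An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Stat. Phys.} 55, 1989.
\bibitem{DJ} L. Dort and E. Jacob. Local weak limit of dynamical inhomogeneous random graphs. arXiv:2303.17437.
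\bibitem{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{GGM} A. Galanis, L. A. Goldberg and X. Mifsud. Logarithmic mixing of random walks on dynamical random cluster models. arXiv:2605.06511.
\bibitem{GL} S. Ganguly and J. R. Lee. Chemical subdiffusivity of critical 2D percolation. \emph{Comm. Math. Phys.} 389, 2022.
\bibitem{GWSB} G. S. Grest, I. Webman, S. A. Safran and A. L. R. Bug. Dynamic percolation in microemulsions. \emph{Phys. Rev. A} 33, 1986.
\bibitem{Gu1} C. Gu, J. Jiang, Y. Peres, Z. Shi, H. Wu and F. Yang. Random walk on dynamical percolation in Euclidean lattices: separating critical and supercritical regimes. arXiv preprint, 2024.
\bibitem{Gu2} C. Gu, J. Jiang, Y. Peres, Z. Shi, H. Wu and F. Yang. Speed of random walk on dynamical percolation in nonamenable transitive graphs. arXiv preprint, 2024.
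\bibitem{HPS} O. H\"aggstr\"om, Y. Peres and J. E. Steif. Dynamical percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.
\bibitem{HaS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128, 1990.
\bibitem{HS} J. Hermon and P. Sousi. A comparison principle for random walk on dynamical percolation. \emph{Ann. Probab.} 48, 2020.
\bibitem{HMS} T. Hutchcroft, E. Michta and G. Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51, 2023.
\bibitem{Kes} H. Kesten. Subdiffusive behavior of random walk on a random cluster. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 22, 1986.
\bibitem{KN09} G. Kozma and A. Nachmias. The Alexander-Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.
\bibitem{KN11} G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24, 2011.
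\bibitem{LPP} R. Lyons, R. Pemantle and Y. Peres. Ergodic theory on Galton-Watson trees: speed of random walk and dimension of harmonic measure. \emph{Ergodic Theory Dynam. Systems} 15, 1995.
\bibitem{LZ} T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
\bibitem{OS07} R. O'Donnell and R. A. Servedio. Learning monotone decision trees in polynomial time. \emph{SIAM J. Comput.} 37, 2007.
\bibitem{OS20} S. Olesker-Taylor and P. Sousi. Cutoff for random walk on dynamical Erd\H os-R\'enyi graph. arXiv:1807.04719.
\bibitem{PSS20} Y. Peres, P. Sousi and J. E. Steif. Mixing time for random walk on supercritical dynamical percolation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{PSS15} Y. Peres, A. Stauffer and J. E. Steif. Random walks on dynamical percolation: mixing times, mean squared displacement and hitting times. \emph{Probab. Theory Related Fields} 162, 2015.
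\bibitem{Rei} D. Reimer. Proof of the van den Berg-Kesten conjecture. \emph{Combin. Probab. Comput.} 9, 2000.
\end{thebibliography}

\end{document}
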